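\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\CT}{\operatorname{CT}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Vanishing Orders of Rational Integrals and Binomial Identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

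\begin{abstract}
We prove that a nonzero period of a rational function, of degree $d$ in $n$ variables and degree $e$ in a parameter, vanishes to order less than $2e(n+1)(d+n)^{2n}$ at every value of the parameter. The polar locus may be arbitrarily singular, and the bound does not involve the coefficients. It follows that singly exponentially many initial terms decide the equality of diagonals and of multiple binomial sums. As a further application, the inclusion problem for weakly unambiguous Parikh automata lies in PSPACE.
\end{abstract}

\maketitle

\section{Introduction}

Zeilberger observed in \cite{Zei} that an identity between binomial sums can be proved by checking finitely many of its instances. The difference of the two sides satisfies a linear recurrence with polynomial coefficients, so it is determined by an initial segment. To use this principle without computing the recurrence, one needs an \emph{a priori} bound on the length of that segment. For single hypergeometric sums such a bound was obtained by Yen \cite{Yen}, and Guo, Hou and Sun \cite{GHS} gave a procedure producing much smaller values for particular identities.

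For multiple sums the question has a geometric form. By work of Bostan, Lairez and Salvy \cite{BLS2}, the generating functions of multiple binomial sums are exactly the diagonals of rational power series, and these are periods of rational integrals. We are therefore asking to what order a nonzero period can vanish. Hilbert's basis theorem shows that, for diagonals, there is a bound depending only on the degree $d$ and the number $n$ of variables. It does not say how large this bound is.

The differential equation of a period has order and degree $d^{O(n)}$ \cite{BLS1}; see \cite{CCMZ} for singly exponential bounds for diagonals of D-finite series. Such estimates do not control the order of vanishing, as the equation $tF'=KF$ shows. One must also bound the roots of an indicial polynomial. The usual way to do so is through the height of the equation, which costs a further exponential and brings in the size of the coefficients. This is the method of Bostan, Carayol, Koechlin and Nicaud \cite{BCKN}, who needed a zero test for the counting series of Parikh automata and obtained a doubly exponential one.

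We will remove both the second exponential and the dependence on the coefficients. In place of heights we use the Fuchs relation, by which a large exponent at one point must be compensated at other points. This Wronskian argument was applied by Marde\v{s}i\'c \cite{Mar} to generic Abelian integrals. Uniform bounds for integrals over one-dimensional cycles and paths also appear in \cite{BNY} and \cite{BB}. The difficulty in our setting is that the compensation must be bounded for an arbitrarily degenerate integrand in any dimension.

We do so with a two-parameter unfolding. One parameter smooths the polar locus, following Dwork and Christol (see \cite{BLS1}), and controls the monodromy. The other deforms the denominator in the direction of the numerator. It exhibits the period as a component of the integral of a logarithmic form. Such integrals have only logarithmic growth, a classical principle which also enters the work of Duistermaat and van der Kallen \cite{DvdK}.

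\subsection{Results}
Our conclusions are as follows.
\begin{enumerate}
\item Let $P,Q\in\CC[t,x_1,\ldots,x_n]$ have total degree at most $d$ in $x$ and degree at most $e$ in $t$. A nonzero period of $(P/Q)\,dx/x$ has order less than
$$2e(n+1)(d+n)^{2n}$$
at every point of the $t$-line, singular or not (Theorem \ref{main}).

\item Let a rational power series in $n$ variables, over a field of characteristic zero, have numerator and denominator of degree at most $d$. If the first $2(n+1)(d+2n)^{2n}$ terms of its diagonal vanish, then the diagonal is zero. The first $(d-1)^n$ terms do not suffice (Corollary \ref{diag} and Example \ref{sharp}).

\item Consider an identity between multiple sums whose summands are products of at most $l$ binomial coefficients or their reciprocals. It can be verified on an explicit initial range. For fixed $l$, the length of this range is polynomial in all remaining discrete data, including the number of summation indices (Theorem \ref{binom}).

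\item If the language of one weakly unambiguous Parikh automaton is not contained in that of another, there is a witness of singly exponential length. Inclusion is decidable in polynomial space, and in polynomial time for fixed dimension and unary input (Theorem \ref{parikh}). The best earlier bounds known to us, for both length and time, are the doubly exponential ones of \cite{BCKN}.
\end{enumerate}

\subsection{Overview}
Section \ref{prelim} fixes notation and lists the classical theorems that we use.

Section \ref{integrals} contains the proof of the main estimate. The discriminant of the unfolding assigns a multiplicity $\mu_p$ to each $p\in\PP^1$, and the sum of these multiplicities is known. We show that $\mu_p$ bounds both the rank of the local variation and the order of the pole at $p$. The theorem then follows by counting zeros of a Wronskian.

In Section \ref{formal} we pass to formal constant terms and diagonals. Sections \ref{sums} and \ref{automata} treat binomial sums and automata.

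\subsection{Remarks}
We do not determine the exact order of growth. For fixed $n$, the largest order of a nonzero diagonal lies between $(d-1)^n$ and a constant multiple of $d^{2n}$. Our constants are also too large to compete with creative telescoping on an individual identity.

Sums with unbalanced factorials, such as $\sum_k\binom{m}{k}k!$, belong to Yen's class but not to ours. Their generating functions have irregular singularities, and it would be interesting to find an analogue of Proposition \ref{poles} for them.

\section{Preliminary definitions}\label{prelim}

Let $n,d,e\geq1$. Write $x=(x_1,\ldots,x_n)$ and
$$\frac{dx}{x}:=\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_n}{x_n}.$$
A fraction $P/Q$ of polynomials in $t$ and $x$ has \emph{type} $(n,d,e)$ if $P$ and $Q$ have total degree at most $d$ in $x$ and degree at most $e$ in $t$. We do not ask that $Q$ be squarefree or prime to $P$. The sum and the product of fractions of types $(n,d,e)$ and $(n,d',e')$ have type $(n,d+d',e+e')$. Set
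$$\mathsf{B}(n,d,e):=2e(n+1)(d+n)^{2n}.$$

The \emph{local coordinate} at $p\in\PP^1$ is $u=t-p$ if $p$ is finite and $u=1/t$ if $p=\infty$. Let $f$ be a multivalued holomorphic function on a punctured disc about $p$ whose branches span a finite-dimensional space. Taking a logarithm of the monodromy shows that $f$ has a unique expansion
\begin{equation}\label{expansion}
f=\sum_{\lambda,j}c_{\lambda,j}\,u^\lambda(\log u)^j,
\end{equation}
where $j$ is bounded and $\lambda$ runs over finitely many cosets of $\ZZ$ in $\CC$. If $f$ depends holomorphically on a further variable $v$, and its branches as functions of $(u,v)$ span a finite-dimensional space, then the $c_{\lambda,j}$ are holomorphic in $v$.

The \emph{exponents} of $f$ are those $\lambda$ for which some $c_{\lambda,j}$ is nonzero. We call $f$ \emph{moderate} if its exponents are rational and bounded below. In this case $\ord_pf$ denotes the least exponent, with $\ord_p0=\infty$.

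We will use four classical facts.

\begin{enumerate}
\item[(C1)] The discriminant $\Disc$ of forms $B$ of degree $D\geq2$ in $n+1$ variables is an irreducible homogeneous polynomial of degree $(n+1)(D-1)^n$ \cite{GKZ}. Over $\{\Disc\neq0\}$, the groups $H_n(\PP^n\setminus\{B=0\},\CC)$ form a local system of rank
$$\frac{(D-1)^{n+1}+(-1)^{n+1}(D-1)}{D}\leq(D-1)^n.$$
The tube map makes this system a quotient of $H_{n-1}(\{B=0\},\CC)$ \cite{Gri}. Hence, by the Picard--Lefschetz formula \cite{Lam}, the monodromy $T$ of a small transverse loop about a general point of $\{\Disc=0\}$ satisfies $\rank(T-1)\leq1$.

\item[(C2)] A morphism of complex algebraic varieties is a locally trivial topological fibration over a dense Zariski open subset of the target \cite{Ver}.

\item[(C3)] Let $a,g\in\CC[u^{\pm1},x]$ and $X_u:=\{x\in(\CC^*)^n\mid g(u,x)\neq0\}$. If $\gamma_u\in H_n(X_u,\CC)$ is a multivalued flat section over a small punctured disc, then $\int_{\gamma_u}(a/g)\,dx/x$ is moderate. This combines the regularity theorem and the monodromy theorem \cite{Del}.

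\item[(C4)] Semialgebraic sets can be triangulated. A continuous semialgebraic map is semialgebraically trivial over each piece of a finite semialgebraic partition of its target (Hardt's theorem), so its finite fibres have bounded cardinality. A semialgebraic function of $u>0$ is $O(u^{-C})$ as $u\to0$, for some $C$. For these statements see \cite{BCR}. Smooth forms can be integrated over compact semialgebraic chains, and Stokes' formula holds \cite{Her}.
\end{enumerate}

\section{Integrals}\label{integrals}

This section is devoted to the following estimate.

\begin{theorem}\label{main}
Let $P/Q$ be a fraction of type $(n,d,e)$ over $\CC$. Let $\gamma$ be a compact $n$-cycle in $(\CC^*)^n$ on which $Q(t_0,x)$ does not vanish, and for $t$ near $t_0$ set
$$F(t):=\int_\gamma\frac{P(t,x)}{Q(t,x)}\,\frac{dx}{x}.$$
Then $F$ continues analytically along all paths avoiding a finite subset of $\PP^1$, and each branch is moderate at every $p\in\PP^1$. If $F\neq0$, then each branch satisfies
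$$\ord_pF<\mathsf{B}(n,d,e).$$
\end{theorem}

The use of $dx/x$ is no restriction. A compact cycle in $\CC^n$ lies in $(\CC^*)^n$ after a translation of coordinates, and one may then multiply the numerator by $x_1\cdots x_n$.

\subsection{The unfolding}
Put
$$D:=d+n+1,\qquad \rho:=(d+n)^n,\qquad \kappa:=(n+1)\rho.$$
For a polynomial $A$ of degree at most $d$ in $x$, let $A^h$ be its homogenization to degree $d$ in $x_0,\ldots,x_n$.

\begin{definition}
The \emph{unfolding} of $P/Q$ is the family of forms of degree $D$
$$B(t,\eps,\eta):=x_0x_1\cdots x_n\,(Q^h+\eps P^h)+\eta\,(x_0^D+\cdots+x_n^D).$$
For $A\in\CC[t,\eps,x]$ of degree at most $d$ in $x$, define
$$I_A(t,\eps,\eta):=\int_\gamma\frac{A^h\,\Omega}{B},\qquad
\Omega:=\sum_{i=0}^n(-1)^ix_i\,dx_0\wedge\cdots\wedge\widehat{dx_i}\wedge\cdots\wedge dx_n.$$
\end{definition}

The integrand is a regular $n$-form on $\PP^n\setminus\{B=0\}$. The function $I_A$ is holomorphic near $(t_0,0,0)$, and
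$$I_A(t,\eps,0)=\int_\gamma\frac{A}{Q+\eps P}\,\frac{dx}{x}.$$
In particular, $F(t)=I_P(t,0,0)$.

The polynomial $\Delta(t,\eps,\eta):=\Disc B$ has degree at most $e\kappa$ in $t$. It is nonzero, because its coefficient of $\eta^\kappa$ is the discriminant of the Fermat form.

\begin{definition}
Define nonzero polynomials $\Delta_1$ and $\Delta_0$ by
$$\Delta=\eta^{\nu}\big(\Delta_1(t,\eps)+O(\eta)\big),\qquad
\Delta_1=\eps^{\nu'}\big(\Delta_0(t)+O(\eps)\big).$$
For finite $p$, let $\mu_p$ be the multiplicity of $p$ as a zero of $\Delta_0$. Let $\mu_\infty:=e\kappa-\deg\Delta_0$ and $S:=\{\Delta_0=0\}\cup\{\infty\}$.
\end{definition}

Thus
\begin{equation}\label{total}
\sum_{p\in\PP^1}\mu_p=e\kappa.
\end{equation}
After moving $t_0$ slightly, we may assume that $t_0\notin S$.

\subsection{Monodromy}
The line $\eps=\eta=0$ will usually lie inside the discriminant. The first lemma allows us to reach it from outside.

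\begin{lemma}\label{extend}
Let $X$ be a connected complex manifold with universal cover $\tilde X$, and let $V\subseteq X$ be a small ball. Let $R\subseteq\CC^k$ be a product of annuli or punctured discs centred at $0$, and let $\hat R$ be the smallest polydisc containing $R$. Suppose that $f$ is holomorphic on $V\times\hat R$ and continues along all paths in $X\times R$ starting in $V\times R$. Then $f$ extends holomorphically to $\tilde X\times\hat R$.
\begin{proof}
Lift $V$ to $\tilde X$. The fundamental group of $\tilde X\times R$ is generated by loops in $V\times R$, where $f$ is single-valued. So $f$ is single-valued on $\tilde X\times R$. Expand it as a Laurent series in the coordinates of $R$. The coefficients are holomorphic on $\tilde X$. Those belonging to a monomial with a negative exponent vanish on $V$, hence everywhere. The remaining power series converges locally uniformly on $\tilde X\times\hat R$.
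\end{proof}
\end{lemma}

\begin{lemma}\label{rank}
Let $\phi$ be a holomorphic map from a neighbourhood of a closed disc to the space of forms of degree $D$. Suppose that $\Disc\circ\phi$ has no zero on the boundary and $\mu$ zeros inside, counted with multiplicity. Then the monodromy $T$ of the local system in \emph{(C1)} along the boundary satisfies $\rank(T-1)\leq\mu$.
\begin{proof}
Add a small general form to $\phi$. This changes neither $\mu$ nor the conjugacy class of $T$. The new disc meets the discriminant transversally in $\mu$ general points, so $T$ is a product of $\mu$ Picard--Lefschetz transformations. The claim follows from (C1) and the identity $T_1T_2-1=(T_1-1)T_2+(T_2-1)$.
\end{proof}
\end{lemma}

\begin{proposition}\label{continue}
Let $A\in\CC[t,\eps,x]$ have degree at most $d$ in $x$.
\begin{enumerate}
\item As a germ in three variables, $I_A$ continues along all paths in $(\PP^1\setminus S)\times\{(0,0)\}$. The resulting branches at $(t_0,0,0)$ span a space $\mathcal{W}_A$ of dimension at most $\rho$. On this space, the local monodromy $T_p$ at $p\in S$ satisfies $\rank(T_p-1)\leq\mu_p$.
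\item The germ $I_A(t,\eps,0)$ continues along all paths in $\{\Delta_1\neq0\}$ starting near $(t_0,0)$.
\end{enumerate}
\begin{proof}
By transport of the cycle, $I_A$ continues along all paths in $\{\Delta\neq0\}$.

(1) Let $X\ni t_0$ be a large open disc from which small closed discs about the finite points of $S$ have been removed. Any given path in $\PP^1\setminus S$ lies in such an $X$, and the inclusion $X\subseteq\PP^1\setminus S$ is a homotopy equivalence. Choose first $c_1>0$ and then $c_2>0$ so small that
\begin{equation}\label{rouche}
\left|\eta^{-\nu}\eps^{-\nu'}\Delta-\Delta_0\right|<|\Delta_0|
\end{equation}
on $X\times R$, where
$$R:=\{c_1/2<|\eps|<2c_1\}\times\{0<|\eta|<2c_2\}.$$
We also take them so small that $I_A$ is holomorphic on $V\times\hat R$ for a disc $V$ about $t_0$. Since $\Delta\neq0$ on $X\times R$, Lemma \ref{extend} extends $I_A$ to $\tilde X\times\hat R$. This gives the continuation, and identifies $\mathcal{W}_A$ with the span of the deck translates of $I_A$.

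Now take germs of these translates at the point $(t_0,c_1,c_2)$. This operation is injective by the identity theorem. Each germ is a continuation of $I_A$ along a loop in $X\times\{(c_1,c_2)\}$, so it is a period of $A^h\Omega/B$. It follows that $\mathcal{W}_A$ is a subquotient of the representation
$$H_n\big(\PP^n\setminus\{B(t_0,c_1,c_2)=0\},\CC\big)$$
of $\pi_1(X)$. By (C1), $\dim\mathcal{W}_A\leq\rho$.

By \eqref{rouche} and Rouch\'e's theorem, $\Delta(t,c_1,c_2)$ has exactly $\mu_p$ zeros in the removed disc about a finite point $p\in S$. It has $\deg\Delta_0$ zeros in the large disc. Consequently the discriminant $u^{e\kappa}\Delta(1/u,c_1,c_2)$ of $u^eB(1/u,c_1,c_2)$ has $\mu_\infty$ zeros in the complementary disc about $\infty$. Lemma \ref{rank} now gives the bound on $\rank(T_p-1)$, since this rank does not increase on passing to a subquotient.

(2) Let $X$ be a relatively compact connected open subset of $\{\Delta_1\neq0\}\subseteq\CC^2$ containing the given path. For small $c$ we have $\Delta\neq0$ on $X\times\{0<|\eta|<c\}$, so Lemma \ref{extend} applies again.
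\end{proof}
\end{proposition}

\subsection{Logarithmic growth}
We next bound the poles of $F$, beginning with a logarithmic integrand.

\begin{lemma}\label{log}
With $g$ and $\gamma_u$ as in \emph{(C3)}, all exponents of
$$\alpha(u):=\int_{\gamma_u}\frac{u\,\partial_ug}{g}\,\frac{dx}{x}$$
lie in $\QQ_{\geq0}$.
\begin{proof}
By (C3), $\alpha$ is moderate. If it had a leading term $cu^\lambda(\log u)^j$ with $\lambda<0$, a primitive of $\alpha\,du/u$ would be asymptotic to $(c/\lambda)u^\lambda(\log u)^j$. It therefore suffices to show that
\begin{equation}\label{logbound}
\int_s^{s_0}\alpha(u)\,\frac{du}{u}=O\big(|\log s|^{n+1}\big)
\end{equation}
as $s\to0$ through positive real values.

By (C4), for small $s_0$ the family $\mathcal{X}:=\{(u,x)\mid 0<u\leq s_0,\ x\in X_u\}$ is semialgebraically trivial over $(0,s_0]$. Represent $\gamma_{s_0}$ by a compact semialgebraic cycle. Moving this cycle by the trivialization sweeps out a semialgebraic $(n+1)$-chain $\Gamma$. Let $\Gamma_s$ be its compact part over $[s,s_0]$.

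Put $g_0:=g$ and $g_i:=x_i$ for $1\leq i\leq n$, and consider
$$\Theta:=d\log g_0\wedge\cdots\wedge d\log g_n=\frac{\partial_ug}{g}\,du\wedge\frac{dx}{x}.$$
This form is closed and restricts to zero on each fibre. Its integral over a chain with boundary in two fibres therefore depends only on the relative homology class. Over a short interval, the class of $\Gamma$ is represented by the product of the interval with a fixed cycle. Subdividing $[s,s_0]$, we find that the left side of \eqref{logbound} equals $\int_{\Gamma_s}\Theta$.

The maximum of $\sum_i(|g_i|+|g_i|^{-1})$ on $\Gamma_s$ is a finite semialgebraic function of $s$. By (C4), there is a constant $C$ with $\big|\log|g_i|\big|\leq C|\log s|$ on $\Gamma_s$ for all $i$ and all small $s$.

Write $d\log g_i=d\log|g_i|+\sqrt{-1}\,d\arg g_i$ and expand $\Theta$ into $2^{n+1}$ terms. Up to a constant of modulus one, each term is the pullback of the invariant volume form of a group $\RR_{>0}^a\times(S^1)^{n+1-a}$ under a semialgebraic map from $\Gamma$. The finite fibres of this map have bounded cardinality, and the infinite fibres lie over a set of measure zero. By the area formula, the integral of the term over $\Gamma_s$ is at most a constant times the volume of the image of $\Gamma_s$. That volume is $O(|\log s|^a)$, which proves \eqref{logbound}.
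\end{proof}
\end{lemma}

The form $(P/Q)\,dx/x$ need not be logarithmic. The parameter $\eps$ lets us apply the lemma to it nonetheless, with a loss measured by $\mu_p$.

\begin{proposition}\label{poles}
At each $p\in\PP^1$, every branch of $F$ is moderate and has order at least $-\mu_p$.
\begin{proof}
For $p\notin S$ the branches are holomorphic, so let $p\in S$ and $\mu:=\mu_p$. On the plane $\eta=0$, consider the one-form
$$\omega:=I_{\partial_t(Q+\eps P)}\,dt+I_P\,d\eps=\int_\gamma d_{t,\eps}\log(Q+\eps P)\,\frac{dx}{x}.$$
It is closed, and so are all of its continuations.

Let $u$ be the local coordinate at $p$. After multiplication by $u^{e\kappa}$ if $p=\infty$, we can write
$$\Delta_1=\eps^{\nu'}\big(u^\mu a(u)+\eps\,b(u,\eps)\big),$$
where $a$ and $b$ are polynomials and $a(0)\neq0$. Substitute $\eps=vu^\mu$. Then $\Delta_1\neq0$ for $0<|u|<c_0$ and $0<|v|<c$, provided $c_0$ and $c$ are small.

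Fix a branch of $F$ at a point of $\{0<|u|<c_0\}$. By Proposition \ref{continue}(1), the path defining this branch also continues $\omega$ to a neighbourhood of that point in the $(u,v)$-plane. Shrink $c$ if necessary. Proposition \ref{continue}(2) and Lemma \ref{extend} then extend $\omega$ to the universal cover of $\{0<|u|<c_0\}\times\{|v|<c\}$. There we write
$$\omega=\alpha(u,v)\,\frac{du}{u}+\beta(u,v)\,dv.$$
By construction and by closedness,
\begin{equation}\label{closed}
\beta(u,0)=u^\mu F,\qquad u\,\partial_u\beta=\partial_v\alpha.
\end{equation}
The branches of $\alpha$ and $\beta$ about $u=0$ span finite-dimensional spaces, by Proposition \ref{continue}(1). So both have expansions \eqref{expansion} with coefficients holomorphic in $v$.

By (C2), the varieties $\{x\in(\CC^*)^n\mid Q+\eps P\neq0\}$ form a fibration over a dense Zariski open set $U\subseteq\{\Delta_1\neq0\}$. A path in $\{\Delta_1\neq0\}$ with endpoints in $U$ is homotopic to a path in $U$. Thus every branch of $\omega$ over $U$ is obtained by replacing $\gamma$ with a flat family of cycles. For all but finitely many $v$, the curve $\eps=vu^\mu$ lies in $U$ for small $u\neq0$. For these $v$, Lemma \ref{log} applies with $g=Q+vu^\mu P$, and shows that the exponents of $\alpha(\cdot,v)$ lie in $\QQ_{\geq0}$.

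The coefficients of $\alpha$ with $\lambda\notin\QQ_{\geq0}$ therefore vanish identically in $v$. The same is then true of $\partial_v\alpha$. For $\lambda\neq0$, the operator $u\partial_u$ is injective on $u^\lambda\CC[\log u]$. By \eqref{closed}, the exponents of $\beta$ also lie in $\QQ_{\geq0}$. Setting $v=0$ gives the result.
\end{proof}
\end{proposition}

\subsection{The Wronskian}

\begin{proof}[Proof of Theorem \ref{main}]
Only the upper bound remains. Let $\mathcal{V}$ be the span of the branches of $F\neq0$, and let $r:=\dim\mathcal{V}$. Setting $\eps=\eta=0$ makes $\mathcal{V}$ a quotient of $\mathcal{W}_P$. Thus $r\leq\rho$, and $\rank(T_p-1)\leq\mu_p$ on $\mathcal{V}$ for every $p$. By Proposition \ref{poles}, all elements of $\mathcal{V}$ have order at least $-\mu_p$ at $p$.

Let $w_p$ be the order at $p$ of the Wronskian of a basis of $\mathcal{V}$, computed in the local coordinate. The Wronskian $W$ computed in the coordinate $t$ is nonzero and moderate, and monodromy multiplies it by constants. So $dW/W$ is a rational one-form whose residues are the orders of $W$. Passing to $u=1/t$ multiplies the Wronskian by $\pm u^{-r(r-1)}$. The residue theorem gives
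\begin{equation}\label{fuchs}
\sum_{p\in\PP^1}w_p=-r(r-1).
\end{equation}
On the other hand, expanding the determinant shows that any basis $f_1,\ldots,f_r$ satisfies
\begin{equation}\label{det}
w_p\geq\sum_{j=1}^r\ord_pf_j-\binom r2.
\end{equation}

Fix $p$ and put $r':=\max(r-\mu_p,0)$. The kernel of $T_p-1$ has dimension at least $r'$ and consists of meromorphic functions. By Gaussian elimination it has a basis with distinct integer orders. We can therefore choose a basis of $\mathcal{V}$ with $\ord_pf_j\geq\ell_j$, where
$$\ell_j:=\begin{cases}-\mu_p+j-1&\text{if }j\leq r',\\ -\mu_p&\text{if }j>r'.\end{cases}$$
Since $\binom r2-\binom{r'}2\leq(r-1)\mu_p$, inequality \eqref{det} yields
\begin{equation}\label{lower}
w_p\geq\sum_j\ell_j-\binom r2\geq-(2r-1)\mu_p.
\end{equation}

Suppose that a branch of $F$ has order $K$ at $p_0$. We may exchange it for a suitable member of the basis chosen at $p_0$. As every $\ell_j$ is at most $r-1$, we obtain
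$$w_{p_0}\geq K-(r-1)-(2r-1)\mu_{p_0}.$$
Add to this the inequalities \eqref{lower} for $p\neq p_0$, and apply \eqref{total} and \eqref{fuchs}. The result is
$$K\leq(2r-1)e\kappa-(r-1)^2<2\rho e\kappa=\mathsf{B}(n,d,e).\qedhere$$
\end{proof}

\section{Formal series}\label{formal}

Let $\Bbbk$ be a field of characteristic zero. As in \cite{BLS2}, we expand rational functions in the field of iterated Laurent series
$$\Bbbk((x_n))\cdots((x_1))((t)).$$
For $R$ in this field, let $\CT R\in\Bbbk((t))$ be the coefficient of $x_1^0\cdots x_n^0$.

\begin{theorem}\label{ct}
If $R$ has type $(n,d,e)$ over $\Bbbk$, then $\CT R$ is zero or has order less than $\mathsf{B}(n,d,e)$ in $t$.
\begin{proof}
The coefficients of $R=P/Q$ generate a subfield that embeds in $\CC$, so we may take $\Bbbk=\CC$. Write $Q=t^j(Q_0(x)+tQ_1(t,x))$ with $Q_0\neq0$. Write also $Q_0=cx^a(1-G)$, where $cx^a$ is the leading term in the iterated Laurent field. Choose radii $0<r_1\ll\cdots\ll r_n\ll1$ so that the absolute values of the terms of $G$ have sum less than $1$ on the torus $\gamma=\{|x_i|=r_i\}$. For small $t\neq0$, the geometric series defining the expansion of $R$ converge absolutely on $\gamma$. Hence
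$$\CT R=(2\pi\sqrt{-1})^{-n}\int_\gamma R\,\frac{dx}{x},$$
and we apply Theorem \ref{main} at $p=0$.
\end{proof}
\end{theorem}

A \emph{rational power series of degree at most $d$} is the expansion $R=\sum_aR_ax^a$ of a fraction $P/Q\in\Bbbk(x)$ with $Q(0)\neq0$ and $\deg P,\deg Q\leq d$. Its \emph{diagonal} is $\Diag R:=\sum_kR_{(k,\ldots,k)}t^k$.

\begin{corollary}\label{diag}
Let $R$ be a rational power series of degree at most $d$ in $n$ variables. Then $\Diag R$ is zero or has order less than $2(n+1)(d+2n)^{2n}$.
\begin{proof}
We have
$$\Diag R=\CT\frac{x_1\cdots x_n\,R}{x_1\cdots x_n-t},$$
and this fraction has type $(n,d+n,1)$.
\end{proof}
\end{corollary}

The exponential dependence on $n$ cannot be avoided.

\begin{example}\label{sharp}
Let $q:=d-1\geq2$ and $R:=G/(1-G)$, where
$$G:=x_1^qx_2+x_2^qx_3+\cdots+x_{n-1}^qx_n+x_n^q.$$
For $k\geq1$, the coefficient of $t^k$ in $\Diag R$ is nonzero exactly when the equations
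$$k=qk_1,\qquad k=k_{j-1}+qk_j\quad(2\leq j\leq n)$$
have a solution in $\NN^n$. The unique rational solution is
$$k_j=k\,\frac{q^{j-1}-q^{j-2}+\cdots\pm1}{q^j}.$$
The alternating sum is positive and prime to $q$. So $\Diag R$ has order exactly $(d-1)^n$.
\end{example}

Because Theorem \ref{ct} holds over any field of characteristic zero, it also applies to sequences with several indices.

\begin{corollary}
Let $R$ and $R'$ be rational power series of degree at most $d$ in $n$ variables. If some monomial occurs in both, then so does a monomial of total degree less than $\mathsf{B}(n,(n+1)d,d)$.
\begin{proof}
Over $\Bbbk(c_1,\ldots,c_n)$ we have
$$\CT\big(R(tc_1/x_1,\ldots,tc_n/x_n)\,R'(x)\big)=\sum_aR_aR'_a\,c^a\,t^{|a|}.$$
Multiplying the numerator and denominator of the first factor by $(x_1\cdots x_n)^d$ gives a fraction of type $(n,(n+1)d,d)$.
\end{proof}
\end{corollary}

\section{Binomial sums}\label{sums}

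For $a,b\in\ZZ$, let $\binom ab$ be the coefficient of $z^b$ in the power series $(1+z)^a$. Let $\binom ab^{-1}$ denote its reciprocal if $0\leq b\leq a$, and zero otherwise.

\begin{definition}
Let $g,l,h\geq1$ and $s\geq0$. A \emph{sum of format $(g,s,l,h)$} is a sequence indexed by $m\in\NN^g$ of the form
$$\sum_{k\in\NN^s,\ |k|\leq h|m|}\ \prod_{i=1}^g c_i^{m_i}\prod_{j=1}^s(c'_j)^{k_j}\prod_{i=1}^l\binom{a_i(m,k)}{b_i(m,k)}^{\pm1}.$$
Here the $c_i$ and $c'_j$ are complex numbers, and each factor has its own sign. The $a_i$ and $b_i$ are affine forms whose coefficients, including constant terms, are integers of absolute value at most $h$.
\end{definition}

Inequalities $b\geq0$ among the indices can be imposed by factors $\binom bb$, and polynomial weights can be built from factors $\binom a1$.

\begin{theorem}\label{binom}
Let $f$ be a complex linear combination of $q$ sums of format $(g,s,l,h)$, and put $\sigma:=g+s$. If $f(m)=0$ whenever
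$$|m|<(22\,qhl\sigma)^{10l+3},$$
then $f(m)=0$ for all $m\in\NN^g$.
\begin{proof}
We first write both kinds of factor as integrals over the same compact cycle. Let
$$N(\xi):=\sum_{i=1}^3(\xi_i-2)^2-1,\qquad y:=\frac{\xi_1-1}{2}.$$
Let $\tau\subseteq(\CC^*)^3\setminus\{N=0\}$ be a thin tube over the real sphere $\{N=0\}\cap\RR^3$. The residue of $d\xi/N$ on this sphere is half the area form, and $y$ is uniformly distributed on $[0,1]$ with respect to area. With a suitable orientation, therefore,
$$\int_0^1\phi(y)\,dy=\frac{1}{4\pi^2\sqrt{-1}}\int_\tau\phi(y)\,\frac{\xi_1\xi_2\xi_3}{N}\,\frac{d\xi}{\xi}$$
for every polynomial $\phi$. Let $\gamma_0:=\tau\times\{|z|=|z'|=1/4\}$. On $\gamma_0$ we have the convergent expansion
$$E:=\frac{1-y(1-y)zz'}{(1-yz)^2(1-(1-y)z')^2}=\sum_{i,j\geq0}(i+j+1)(yz)^i((1-y)z')^j.$$
Let $\mathcal{L}[\Phi]$ be the integral of $\Phi\,\xi_1\xi_2\xi_3/N$ against the logarithmic volume form on $\gamma_0$, normalized by $\mathcal{L}[1]=1$. Cauchy's formula and the beta integral give
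$$\binom ab=\mathcal{L}\big[(1+z)^az^{-b}\big],\qquad\binom ab^{-1}=\mathcal{L}\big[E\,z^{-b}(z')^{b-a}\big]$$
for all integers $a$ and $b$.

Use a separate copy of these five variables for each of the $l$ factors. Up to a constant, a summand becomes the integral over $\gamma_0^l$ of
$$H\,R_0\prod_{i=1}^gR_i^{m_i}\prod_{j=1}^sS_j^{k_j}$$
against the logarithmic volume form. Here $H$ is a quotient of polynomials of degree at most $10l$. Each $R_i$ and $S_j$ is a quotient of polynomials of degree at most $2hl$. None of the denominators vanishes on $\gamma_0^l$.

Fix $\lambda\in\CC^g$, multiply by $\lambda^mt^{|m|}$, and sum over $k$ and $m$. With one further variable $w$, the generating function is a constant multiple of the integral of
\begin{equation}\label{kernel}
\frac{H\,R_0}{(1-w)\prod_{j}(1-wS_j)\prod_{i}(1-t\lambda_iR_iw^{-h})}
\end{equation}
over $\gamma_0^l\times\{|w|=c\}$. Indeed, taking the constant term in $w$ imposes $|k|\leq h|m|$. The geometric series converge when first $c$ and then $|t|$ are chosen small.

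The fraction \eqref{kernel} has degree at most $g$ in $t$. In the remaining $n:=5l+1$ variables its degree is at most
$$10l+2hl(\sigma+1)+1+s+gh\leq hl(3\sigma+13).$$
The same cycle serves for all $q$ sums. So $\sum_mf(m)\lambda^mt^{|m|}$ is a period of a fraction of type $(n,d,e)$, where $d:=qhl(3\sigma+13)$ and $e:=q\sigma$. Both $d+n$ and $2e(n+1)$ are at most $22\,qhl\sigma$, and hence
$$\mathsf{B}(n,d,e)\leq(22\,qhl\sigma)^{10l+3}.$$
By the hypothesis and Theorem \ref{main}, the generating function vanishes. As $\lambda$ was arbitrary, $f=0$.
\end{proof}
\end{theorem}

\section{Parikh automata}\label{automata}

\begin{definition}
A \emph{Parikh automaton} of dimension $n\geq1$ is a finite automaton whose transitions each carry a letter and a vector in $\NN^n$, together with a semilinear set $C\subseteq\NN^n$. A run is \emph{accepting} if it leads from the initial state to a final state and the sum of its vectors lies in $C$. The automaton is \emph{weakly unambiguous} if every word has at most one accepting run.
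\end{definition}

As in \cite{BCKN}, we assume that $C$ is given by an unambiguous presentation. This expresses it as a finite disjoint union of sets $c_i+\NN P_i$, where each set $P_i$ of period vectors is linearly independent. Thus
$$C(x):=\sum_{c\in C}x^c=\sum_i\frac{x^{c_i}}{\prod_{p\in P_i}(1-x^p)}.$$

\begin{theorem}\label{parikh}
Let $\mathcal{A}$ and $\mathcal{A}'$ be weakly unambiguous Parikh automata whose dimensions have sum $n$. Suppose that each has at most $s$ states and at most $s$ period vectors in total. Suppose also that every vector occurring in either has coordinate sum at most $h$, where $h\geq1$. If $L(\mathcal{A})\not\subseteq L(\mathcal{A}')$, then $L(\mathcal{A})\setminus L(\mathcal{A}')$ contains a word of length less than
$$K:=4s^2(n+1)(9s^2nh)^{2n}.$$
Inclusion is decidable in polynomial space, even when vectors are written in binary. For fixed $n$ and vectors written in unary, it is decidable in polynomial time.
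\begin{proof}
Assign disjoint sets of the variables $x_1,\ldots,x_n$ to the two automata. Let $M$ be the transition matrix of $\mathcal{A}$, in which a transition with vector $v$ contributes $x^{-v}$. Let $\iota$ and $\phi$ be the indicator vectors of the initial and final states. By weak unambiguity, the series counting the words of $L(\mathcal{A})$ by length is
$$\CT\big(\iota^{T}(1-tM)^{-1}\phi\cdot C(x)\big).$$
The entries of $(x_1\cdots x_n)^h(1-tM)$ are polynomials of degree at most $nh$ in $x$. The numerator and denominator of $C(x)$ have degree at most $sh+h$. By Cramer's rule, the displayed fraction has type $(n,3snh,s)$.

The product automaton, with constraint $C\times C'$, is weakly unambiguous and recognizes $L(\mathcal{A})\cap L(\mathcal{A}')$. It has at most $s^2$ states, and the same computation gives a fraction of type $(n,5s^2nh,s^2)$. The difference of the two counting series enumerates $L(\mathcal{A})\setminus L(\mathcal{A}')$. It is the constant term of a fraction of type $(n,8s^2nh,2s^2)$, so the first assertion follows from Theorem \ref{ct}.

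It remains to compare, for each $k<K$, the numbers of accepting runs of length $k$ in $\mathcal{A}$ and in the product. In either automaton, form the graph whose vertices are pairs consisting of a state and a vector with entries at most $Kh$. Its edges are given by the transitions. It has at most $Z:=s^2(Kh+1)^n$ vertices, and the required numbers are sums of entries of powers of its adjacency matrix. The entries of this matrix, and membership in the constraint sets, can be computed in polynomial time.

For fixed $n$ and unary input, $K$ and $Z$ are polynomial in the input size, so we may compute the powers directly. In general, $\log K$ and $\log Z$ are polynomial in the binary input size. Integer matrix powering and iterated addition lie in uniform $\mathrm{NC}^2$ \cite{Cook}, and hence can be carried out in space polylogarithmic in the size of their input \cite{Bor}. Recomputing matrix entries whenever they are needed, we obtain an algorithm that uses polynomial space.
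\end{proof}
\end{theorem}

\end{document}
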